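\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf{A}}\newcommand{\bB}{\mathbf{B}}\newcommand{\bD}{\mathbf{D}}
\newcommand{\bE}{\mathbf{E}}\newcommand{\bF}{\mathbf{F}}\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}\newcommand{\bI}{\mathbf{I}}\newcommand{\bK}{\mathbf{K}}
\newcommand{\bN}{\mathbf{N}}\newcommand{\bP}{\mathbf{P}}\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}\newcommand{\bS}{\mathbf{S}}\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}\newcommand{\bW}{\mathbf{W}}\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}\newcommand{\bZ}{\mathbf{Z}}
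\newcommand{\bSigma}{\boldsymbol{\Sigma}}\newcommand{\bDelta}{\boldsymbol{\Delta}}
\newcommand{\bTheta}{\boldsymbol{\Theta}}\newcommand{\bomega}{\boldsymbol{\omega}}
\newcommand{\cB}{\mathcal{B}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\reals}{\mathbb{R}}\newcommand{\Ex}{\mathbb{E}}
\newcommand{\tO}{\widetilde O}
\newcommand{\cn}[1]{\|#1\|_{\mathrm c}}
\newcommand{\sn}[1]{\|#1\|_{\sharp}}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diag}{diag}

\title{One-Sided Restricted Isometry of Entrywise Sampling and\\
Sample-Optimal Semi-Random Matrix Completion\\ in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the recovery of an $n\times n$ matrix $\bX_*$ of rank $r_*$ and
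coherence $\mu$ from entrywise data chosen by an adversary. The data must
contain a random sample of density $p$, but the algorithm is not told which
entries belong to it. After seeing the sample, the adversary may reveal any
further entries, replace values by intervals, and corrupt $s$ entries in
every row and column. First, we prove a one-sided restricted isometry
inequality for entrywise sampling. It holds for all matrices at once, and
its remainder carries a single logarithm. Second, we show that every
low-rank estimate can be corrected within an explicit convex set on which
this remainder is small, whatever the singular values of $\bX_*$. Finally,
we build such a correction from rank-one updates and project back to low
rank. The resulting method converges \emph{globally and linearly} whenever
$p\geq C\mu r_*(s+\log n)/n$, which is optimal up to the constant. Up to
logarithmic factors, an iteration costs $\mu r_*$ operations per revealed
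entry. Earlier fast algorithms for semi-random completion required $np$ to
exceed a polynomial in $\mu$, $r_*$ and $\log n$. As a consequence, $m$
one-bit comparisons with known random thresholds give root-mean-square error
$O(\mu r_*n\log n/m)$. For bounded coherence, we show that this rate is
optimal up to the logarithm.
\end{abstract}

\section{Introduction}\label{sec:intro}

Matrix completion and its noisy, quantized and censored variants lead to the
rank-constrained problem
\begin{equation}\label{eq:problem}
\min_{\bX\in\reals^{n\times n}:\,\rank(\bX)\leq r} f(\bX),
\qquad f(\bX)=\frac12\sum_{e\in\Gamma}\dist(X_e,I_e)^2 .
\end{equation}
Here $\Gamma$ is the set of revealed entries, and the interval $I_e$ records
what is known about entry $e$ of a target $\bX_*$ of rank $r_*\leq r$ and
coherence $\mu$. The interval is a point for an exact observation and a
half-line for a one-bit observation. Classical theory takes $\Gamma$ to be
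uniformly random. In the \emph{semi-random} model, $\Gamma$ need only contain
a uniformly random set $\Omega$. This covers, for instance, unknown and
unequal sampling probabilities that depend on $\bX_*$.

The two main families of algorithms react differently to this change.
Nuclear-norm minimization cannot be harmed by additional correct entries,
but it requires a large semidefinite program. Low-rank iterations such as
projected gradient descent (ProjGD) are much cheaper.
Zhang~\cite{zhang} proves that ProjGD converges globally, at a linear rate
independent of the condition number of $\bX_*$, under a sharp restricted
curvature condition. He also points out that one unobserved entry already
violates that condition. Extra observations add a second difficulty: Cheng
and Ge~\cite{chengge} show that they can create spurious local minima and
defeat spectral initialization. We prove that a low-rank iteration can
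nevertheless converge globally and linearly, on all such data, from the
information-theoretically optimal number of random samples.

\subsection{Main contributions: restricted isometry and semi-random recovery}

Put $\nu=\mu r_*/n$. The result has one probabilistic, one geometric and one
algorithmic part.

\textbf{Contribution 1: a one-sided restricted isometry inequality.}
Let $\Omega$ contain each entry independently with probability $p$.
Theorem~\ref{thm:rip} states that, with high probability,
\begin{equation}\label{eq:intro_rip}
p\|\bZ_+\|_F^2\leq C\bigl(\|P_\Omega\bZ_+\|_F^2+\sn{\bZ}^2\log n\bigr)
\qquad\text{for every }\bZ\in\reals^{n\times n}.
\end{equation}
Here $\bZ_+$ is the entrywise positive part, and $\sn{\cdot}$ is a
factorization norm defined in Section~\ref{sec:notation}. Because
\eqref{eq:intro_rip} is uniform in $\bZ$, it applies to iterates that depend
on $\Omega$ through an adversary.

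\textbf{Contribution 2: convex localization without a condition number.}
Suppose that $\|\bX-\bX_*\|_F\leq\rho$. From $\bX$ we compute a matrix
$\widehat\bX$ and a convex set that contains $\bX_*-\widehat\bX$ and has
$\sn{\cdot}$-radius $O(\sqrt\nu\rho)$; see Lemma~\ref{lem:local}. If
$p\geq C\nu\log n$, then \eqref{eq:intro_rip} shows that \emph{every}
correction in this set that fits the data is accurate. The algorithm
therefore has no need to identify $\Omega$.

\textbf{Contribution 3: global linear convergence in nearly linear time.}
We find a correction that nearly fits the data using $\tO(\mu r_*)$ rank-one
updates, and then truncate to rank $r$. Suppose that at most $s$ intervals in
each row and column are wrong, and that
\begin{equation}\label{eq:intro_p}
p\geq C\,\frac{\mu r_*\,(s+\log n)}{n}.
\end{equation}
Theorem~\ref{thm:main} shows that, from any initialization with error at most
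$\rho_0$,
\begin{equation}\label{eq:intro_rate}
\|\bX^{(k)}-\bX_*\|_F\leq\max\{2^{-k}\rho_0,\;C\zeta\}.
\end{equation}
The quantity $\zeta$ measures the slack in the intervals \emph{on the hidden
random sample only}, and it vanishes for exact observations. An iteration
costs $\tO((|\Gamma|+\mu r_*n)\mu r_*)$ operations. For polylogarithmic $\mu$
and $|\Gamma|\geq r_*n$, this is, up to logarithms, the cost of evaluating
one rank-$r_*$ factorization on $\Gamma$ entry by entry.
Condition~\eqref{eq:intro_p} is optimal up to the constant.

The theorem also gives a fast rate for one-bit completion. Among many
comparisons with random thresholds, those whose thresholds lie close to the
true entries form a hidden random sample. The remaining comparisons can be
treated as additions by an adversary. Corollary~\ref{cor:onebit} turns this
observation into an error that decays like $1/m$ in the number of bits.

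\subsection{Relationship with earlier guarantees}

For uniform sampling, Cand\`es and Tao~\cite{candestao} showed that order
$\mu r_*n\log n$ entries are necessary. Ding and Chen~\cite{dingchen} came
within a factor $\log(\mu r_*)$ of this bound by nuclear-norm minimization.
Hariri~\cite{hariri} and Yan et al.~\cite{yan} recently removed that factor.
By monotonicity, their theorems give polynomial-time recovery from exact,
uncorrupted semi-random data at the optimal rate. Our proofs do not use them.
What we add is the running time, together with the guarantees for intervals
and corruptions.

Among fast methods for uniform sampling, ProjGD was proposed by Jain, Meka,
and Dhillon~\cite{jmd}. It was shown in~\cite{dingchen} to converge, for
positive semidefinite targets of condition number $\kappa$, when
$np\gtrsim\kappa^6\mu^4r_*^6\log n$. Kelner et al.~\cite{kllst23} complete
incoherent matrices from $\tO(nr_*^{2+o(1)})$ entries in time
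$\tO(nr_*^{3+o(1)})$. They propose the cost of verifying a factorization as
the benchmark for running time. Cai, Lu, and You~\cite{cailuyou} reach
$O(\mu r_*n\log n\log(2\mu r_*\kappa))$ entries with a Riemannian method.

The closest works concern the semi-random model itself. Cheng and
Ge~\cite{chengge} reweight the observations before running a nonconvex
method. Their sample size is polynomial in $\kappa$ and in the inverse
accuracy. Kelner et al.~\cite{kllst24} remove these two polynomial
dependences by adaptive reweighting, and require
$np\geq\mathrm{poly}(\mu,r_*,\log n)$. We replace this polynomial by the
optimal $C\mu r_*\log n$. We also meet the verification benchmark up to the
factor $\mu$ and logarithms. The outer scheme of correcting an estimate and
then reducing its rank, and the idea of reweighting according to the current
residual, appear in~\cite{kllst23,kllst24}.

One-bit completion was introduced by Davenport et al.~\cite{davenport}. For
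uniformly dithered data, Chen et al.~\cite{cwnw} obtain a root-mean-square
error of order $m^{-1/2}$, up to logarithms. Those estimators do not use the
values of the thresholds, whereas ours does. For dense Gaussian or
sub-Gaussian measurements, projected gradient methods are known to attain
errors of order $1/m$, up to logarithms~\cite{matsumoto,chenyuan}. We know of
no earlier efficient algorithm that attains the rate of
Corollary~\ref{cor:onebit} from entrywise comparisons.

Several of our tools have a history. Inequalities resembling
\eqref{eq:intro_rip}, for max-norm balls and with additional logarithms, are
due to Foygel and Srebro~\cite{foygel}. Our proof combines sample
compression~\cite{littlestone}, a level-set argument in the style of Haviv
and Regev~\cite{havivregev}, and the log-determinant potential that
Christiano~\cite{christiano} used in online learning. Trimming rows of the
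factors goes back to~\cite{kmo}; we trim only a final segment of each row,
which avoids the condition number. The inner loop is an instance of Blackwell
approachability~\cite{blackwell}. Its linear optimization step uses sketched
matrix functions as in~\cite{arorakale} and the Lieb--Thirring inequality as
in~\cite{alo}.

\subsection{Organization}
Section~\ref{sec:setting} describes the model and the algorithm.
Section~\ref{sec:rip} proves \eqref{eq:intro_rip}, and
Section~\ref{sec:conv} proves \eqref{eq:intro_rate}.
Section~\ref{sec:cons} contains the applications and lower bounds.
Sections~\ref{sec:disc} and~\ref{sec:concl} discuss the scope of the results.
Two subroutines are analyzed in the appendices.

\section{Problem setting and algorithm}\label{sec:setting}

\subsection{Notation}\label{sec:notation}

We take $n\geq3$. The letters $C,c$ denote positive absolute constants that
may change from line to line; numbered constants are fixed. The notation
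$\tO$ hides powers of $\log n$, or of $\log(n/\delta)$ when a failure
probability $\delta$ is specified. We count real arithmetic operations and
charge $O(nd^2)$ for the singular value decomposition (SVD) of a product
$\bA\bB^T$ with $n\times d$ factors.

We write $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_\infty$ and
$\|\cdot\|_{2,\infty}$ for the spectral norm, the Frobenius norm, the largest
absolute entry and the largest row norm. The Euclidean norm of a vector is
$|\cdot|$. The map $\mathcal P_r$ returns a best approximation of rank at
most $r$, and $P_{\cS}$ sets the entries outside $\cS$ to zero. The dyadic
\emph{levels} are
\[
\cL=\{1,\tfrac12,\tfrac14,\dots,2^{-\lceil\log_2n\rceil}\}.
\]

We view the rows and columns as the $2n$ vertices of a bipartite graph, and
the entries as its edges. The index $i$ always denotes a row, $j$ a column,
and $v$ a vertex of either kind. The degree $\deg\cS$ of a set of entries is
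the largest number of its elements in one row or column. The \emph{cover
norm} is defined by
\[
\cn{\bZ}^2=\min\Bigl\{\sum_va_v:\ a\geq0,\ Z_{ij}^2\leq a_i+a_j
\text{ for all }i,j\Bigr\}.
\]
It is a norm, it is monotone in the absolute values of the entries, and
\begin{equation}\label{eq:cover}
\|P_{\cS}\bZ\|_F^2\leq\deg(\cS)\,\cn{\bZ}^2,\qquad
\cn{\bA\bB^T}=\cn{\bB\bA^T}\leq\|\bA\|_F\|\bB\|_{2,\infty}.
\end{equation}

Let $\gamma_1(\bN)=\inf\{\|\bA\|_F\|\bB\|_{2,\infty}:\bN=\bA\bB^T\}$ and
$\gamma(\bN)=\max\{\gamma_1(\bN),\gamma_1(\bN^T)\}$. These are norms, because
a convex combination of two products is factored by concatenation:
\begin{equation}\label{eq:concat}
\lambda\bA\bB^T+(1-\lambda)\bA'\bB'^T
=[\sqrt\lambda\bA,\sqrt{1-\lambda}\bA']\,
[\sqrt\lambda\bB,\sqrt{1-\lambda}\bB']^T .
\end{equation}
Let $\bX_*=\bU_*\bSigma_*\bV_*^T$ be a compact SVD, and let
$T_*=\{\bA\bV_*^T+\bU_*\bB^T\}$ be the tangent space at $\bX_*$. With $\nu$
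as in Assumption A1 below, define the norm
\[
\sn{\bZ}=\inf\bigl\{\sqrt\nu\,\|\bZ'\|_F+\gamma(\bN):\
\bZ=\bZ'+\bN,\ \bZ'\in T_*\bigr\}.
\]
Every $\bZ'\in T_*$ has a representation with
$\|\bA\|_F^2+\|\bB\|_F^2=\|\bZ'\|_F^2$. Under A1, \eqref{eq:cover} therefore
gives
\begin{equation}\label{eq:compare}
\|\bZ\|_\infty\leq\cn{\bZ}\leq2\sn{\bZ}.
\end{equation}

\subsection{Assumptions}

\textbf{Assumption A1 (Incoherent target).}
The matrix $\bX_*$ is fixed, has rank $r_*\geq1$, and satisfies
\[
\|\bU_*\|_{2,\infty}^2\leq\nu,\qquad\|\bV_*\|_{2,\infty}^2\leq\nu,
\qquad\nu=\mu r_*/n\leq1 .
\]
The search rank satisfies $r_*\leq r\leq\nu n$.

\textbf{Assumption A2 (Hidden random sample).}
Each of two sets $\Omega_+$ and $\Omega_-$ contains every entry independently
with probability $p$. The two sets may depend on each other in any way. For
an integer $s\geq0$ and a sufficiently large absolute constant $C_0$,
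\begin{equation}\label{eq:A2}
p\geq C_0\,\nu\,(s+\log n).
\end{equation}

\textbf{Assumption A3 (Adversarial data).}
The data are a set $\Gamma$ and nonempty closed intervals $I_e$ for
$e\in\Gamma$. We put $I_e=\reals$ for $e\notin\Gamma$. There is a set $\cB$
with $\deg\cB\leq s$ such that $(\bX_*)_e\in I_e$ for every $e\notin\cB$.

The \emph{resolution} of the data is the number $\zeta\in[0,\infty]$ given by
\begin{equation}\label{eq:zeta}
\zeta^2=\frac1p\sum_{e\in\Omega_+\setminus\cB}\bigl(\sup I_e-(\bX_*)_e\bigr)^2
+\frac1p\sum_{e\in\Omega_-\setminus\cB}\bigl((\bX_*)_e-\inf I_e\bigr)^2 .
\end{equation}

\textbf{Discussion of the assumptions.}
The set $\Omega_+$ supplies upper bounds on entries, and $\Omega_-$ supplies
lower bounds. In ordinary semi-random completion,
$\Omega_+=\Omega_-\subseteq\Gamma$, the intervals are points, and $\zeta=0$.
The data and the set $\cB$ may depend arbitrarily on $\bX_*$ and
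$\Omega_\pm$, but not on the internal randomness of the algorithm. Nothing is
assumed about the nonzero singular values of $\bX_*$.

\subsection{Algorithm}\label{sec:alg}

The inputs are the data, the parameters $\nu,r,s$, a failure probability
$\delta\in(0,1/2)$, a factored matrix $\bX^{(0)}$ of rank at most $r$, and a
number $\rho_0>0$ with $\|\bX^{(0)}-\bX_*\|_F\leq\rho_0$. The algorithm is
not given $\Omega_\pm$, $\cB$, $p$ or $\zeta$.

A \emph{trial} from an estimate $\bX$ with radius $\rho$ has four steps,
which are specified in Section~\ref{sec:conv}.
\begin{enumerate}
\item Trim the singular vectors of $\bX$, obtaining $\widehat\bX$.
\item Discard at most $2s+1$ observations with large residuals in each row
and column.
\item Form a correction $\bDelta$ from $M=\lceil C_1\nu n\log^4n\rceil$ rounds
of rank-one updates.
\item Return $\bX^+=\mathcal P_r(\widehat\bX+\bDelta)$.
\end{enumerate}
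This is a ProjGD update in which $\bDelta$ takes the place of the gradient
step. A trial that exceeds the operation count in Lemma~\ref{lem:improve} is
abandoned and returns $\bX$.

Iteration $k$ sets $\rho_k=2^{-k}\rho_0$ and runs
$\lceil C\log(1/\delta)\rceil$ independent trials from $(\bX^{(k)},\rho_k)$.
It then looks for an output that is within $2\rho_k$ of $\bX^{(k)}$, and
within $\rho_k/3$ of more than half of the outputs, in Frobenius norm. Such an
output becomes $\bX^{(k+1)}$. If there is none, $\bX^{(k+1)}=\bX^{(k)}$.

\section{One-sided restricted isometry}\label{sec:rip}

The proof of \eqref{eq:intro_rip} describes a matrix to entrywise accuracy
$\tau$ by a short list of instructions, and then takes a union bound over all
lists. Treating each accuracy separately would lose a logarithm. We avoid the
loss by using one potential for all accuracies.

\subsection{Compression at all scales}

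\begin{lemma}[Log-determinant correction]\label{lem:logdet}
Let $x_1,\dots,x_d$ be vectors of norm at most $1$, and let
$\bSigma=\bI+(\langle x_u,x_v\rangle)_{u,v}$. For $\bK\succ0$, put
\[
\psi(\bK)=\tr(\bK\bSigma)-\log\det(\bK\bSigma)-d .
\]
Then $\psi\geq0$ and $\psi(\bI)\leq d$. Suppose that $0<\varepsilon\leq1$ and
$|(\bK^{-1})_{uv}-\langle x_u,x_v\rangle|>\varepsilon$ for some $u\neq v$.
Then, for some $z=e_u\pm e_v$ and $\eta=\pm\varepsilon/100$, the matrix
$\bK'=\bK+\eta zz^T$ is positive definite and
$\psi(\bK')\leq\psi(\bK)-\varepsilon^2/200$.
\end{lemma}

\begin{proof}
The eigenvalues of $\bK\bSigma$ are positive, and $x-\log x-1\geq0$, so
$\psi\geq0$. The bounds $\tr\bSigma\leq2d$ and $\det\bSigma\geq1$ give
$\psi(\bI)\leq d$.

By polarization, there is $z=e_u\pm e_v$ for which $a=z^T\bK^{-1}z$ and
$b=z^T\bSigma z\in[2,6]$ differ by more than $\varepsilon$. Give $\eta$ the
sign of $a-b$. Then $\eta a\geq x:=\eta b+|\eta|\varepsilon$, and
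$|x|\leq7|\eta|\leq0.07$. Thus $1+\eta a>0$, which implies $\bK'\succ0$.
Moreover,
\[
\psi(\bK')-\psi(\bK)=\eta b-\log(1+\eta a)\leq\eta b-x+x^2
\leq-\frac{\varepsilon^2}{100}+\frac{49\varepsilon^2}{10^4}
\leq-\frac{\varepsilon^2}{200}.\qedhere
\]
\end{proof}

\begin{lemma}[Multiscale compression]\label{lem:compress}
Assume A1. There are sets $\mathcal F_0,\mathcal F_1,\dots$ of matrices,
depending only on $\bX_*$ and $\nu$, such that $|\mathcal F_m|\leq n^{Cm}$
and the following holds. If $\sn{\bZ}<1$, then there are integers $m_\tau$
and matrices $\bZ_\tau\in\mathcal F_{m_\tau}$, for $\tau\in\cL$, with
\[
\|\bZ-\bZ_\tau\|_\infty\leq3\tau,\qquad\sum_{\tau\in\cL}\tau^2m_\tau\leq C .
\]
\end{lemma}

\begin{proof}
Let $u_i$ and $w_j$ be the rows of $\bU_*/\sqrt\nu$ and $\bV_*/\sqrt\nu$.
They have norm at most $1$, and
\[
Z_{ij}=\langle a_i,w_j\rangle+\langle u_i,b_j\rangle+N_{ij},\qquad
\sum_i|a_i|^2+\sum_j|b_j|^2\leq1,\quad\gamma(\bN)<1 .
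\]
We approximate the three terms in stages $\tau=1,\frac12,\dots$, each stage
continuing from the previous one.

\emph{Tangent terms.} Start with $\hat a_i=0$. In stage $\tau$, as long as
$|\langle a_i-\hat a_i,w_j\rangle|>\tau$ for some $i,j$, add $\pm\tau w_j$ to
$\hat a_i$, with the sign of that inner product. This lowers
$|a_i-\hat a_i|^2$ by at least $\tau^2$. Treat the vectors $b_j$ in the same
way. The sum of $\tau^2$ over all these updates, in all stages, is at most
$1$.

\emph{The term $\bN$.} By the definition of $\gamma$, we have
$N_{ij}=\langle f_i,y_j\rangle=\langle x_i,g_j\rangle$, where
$|x_i|,|y_j|\leq1$, $\sum_i|f_i|^2\leq1$ and $\sum_j|g_j|^2\leq1$. Round
$|f_i|$ and $|g_j|$ up to levels $\alpha_i,\beta_j\in\cL$. Then
$\sum_i\alpha_i^2\leq5$ and $\sum_j\beta_j^2\leq5$. The blocks
\[
\{i:\alpha_i=t\}\times\{j:\beta_j\geq t\},\qquad
\{i:\alpha_i>t\}\times\{j:\beta_j=t\},\qquad t\in\cL,
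\]
partition the entries. On a block of level $t$, the matrix $\bN/t$ consists
of inner products of vectors of norm at most $1$. This follows from the first
factorization for the first block, and from the second factorization for the
second. Each of the two blocks has at most
$d_t=\#\{i:\alpha_i\geq t\}+\#\{j:\beta_j\geq t\}$ vertices, and
$\sum_tt^2d_t\leq40/3$.

In stage $\tau$, open the two blocks of level $\tau$ by listing their
vertices, and give each the matrix $\bK=\bI$ indexed by those vertices. Then,
in every open block, apply Lemma~\ref{lem:logdet} for as long as possible,
with $\varepsilon=\tau/t$ if the block has level $t$. The sum of $\tau^2$ over
all updates to this block, in all stages, is at most $200t^2d_t$. At the end
of stage $\tau$, estimate $N_{ij}$ by $t(\bK^{-1})_{ij}$ on the open blocks
and by $0$ on the others. The error is at most $\tau$ in both cases.

\emph{Counting.} Call each update, and each listing of a vertex, an
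instruction. An instruction is determined by its type, at most two vertices,
two levels and two signs. Hence there are at most $n^C$ possible
instructions. The sum $\bZ_\tau$ of the three estimates after stage $\tau$ is
determined by $u_i,w_j$ and the instructions issued so far. Let $m_\tau$ be
their number, and let $\mathcal F_m$ consist of all matrices that arise from
lists of $m$ instructions. If stage $\tau$ issues $m_\tau'$ instructions, then
\[
\sum_\tau\tau^2m_\tau\leq\frac43\sum_\tau\tau^2m_\tau'
\leq\frac43\Bigl(1+402\sum_tt^2d_t\Bigr)\leq C .\qedhere
\]
\end{proof}

\subsection{The sampling inequality}

\begin{theorem}[One-sided restricted isometry]\label{thm:rip}
Assume A1, and let $\Omega$ contain each entry independently with probability
$p\in(0,1]$. With probability at least $1-n^{-12}$, every
$\bZ\in\reals^{n\times n}$ satisfies
\begin{equation}\label{eq:rip}
p\|\bZ_+\|_F^2\leq C\bigl(\|P_\Omega\bZ_+\|_F^2+\sn{\bZ}^2\log n\bigr).
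\end{equation}
\end{theorem}

\begin{proof}
For a fixed set $\cS$ of entries,
$\Ex e^{-|\cS\cap\Omega|}\leq e^{-p|\cS|/2}$. Hence
$p|\cS|\leq2|\cS\cap\Omega|+2x$ with probability at least $1-e^{-x}$. Apply
this to all sets $\cS=\{e:W_e>4\tau\}$ with $m\geq0$, $\bW\in\mathcal F_m$
and $\tau\in\cL$, taking $x=C(m+1)\log n$. By a union bound, with probability
at least $1-n^{-12}$ all these sets satisfy
\begin{equation}\label{eq:sets}
p|\cS|\leq2|\cS\cap\Omega|+C(m+1)\log n .
\end{equation}

By homogeneity, assume $\sn{\bZ}=1/2$. Then $\|\bZ\|_\infty\leq1$ by
\eqref{eq:compare}. The approximations in Lemma~\ref{lem:compress} satisfy
\[
\{e:Z_e>7\tau\}\subseteq\{e:(\bZ_\tau)_e>4\tau\}\subseteq\{e:Z_e>\tau\},
\]
so \eqref{eq:sets} gives
\begin{equation}\label{eq:levelsets}
p\,\#\{e:Z_e>7\tau\}\leq2\,\#\{e\in\Omega:Z_e>\tau\}+C(m_\tau+1)\log n .
\end{equation}
For $0\leq z\leq1$,
\[
z^2\leq196\sum_{\tau\in\cL}\tau^2\mathbf 1\{z>7\tau\}+\frac{49}{n^2},
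\qquad
\sum_{\tau\in\cL}\tau^2\mathbf 1\{z>\tau\}\leq\frac43z^2 .
\]
Multiplying \eqref{eq:levelsets} by $\tau^2$ and summing over $\tau$ proves
\eqref{eq:rip}.
\end{proof}

Let $\mathcal E$ be the event that \eqref{eq:rip} holds for both $\Omega_+$
and $\Omega_-$, and that both sets have degree at most $2np$. Under A1--A2 we
have $np\geq C_0\log n$. Theorem~\ref{thm:rip} and the Chernoff bound then
give $\mathbb P(\mathcal E)\geq1-n^{-10}$. The convergence proof uses no
other property of the sample.

\section{Global linear convergence}\label{sec:conv}

We now specify and analyze a trial from $(\bX,\rho)$. The trial first divides
$\bX$ and the data by $\sqrt\nu\rho$, and it undoes this scaling at the end.
In Sections~\ref{sec:local} and~\ref{sec:inner} we therefore assume
\begin{equation}\label{eq:normal}
\rank(\bX)\leq r,\qquad\|\bX-\bX_*\|_F\leq\nu^{-1/2}.
\end{equation}

\subsection{Convex localization}\label{sec:local}

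Write $\bX=\bU\bD\bV^T$, where $\sqrt\nu\bU$ and $\sqrt\nu\bV$ have
orthonormal columns and $\bD$ is diagonal with nonincreasing positive
entries. In each row of $\bU$, keep the longest initial segment of norm at
most $2$ and set the rest to zero. Call the result $\widehat\bU$. Define
$\widehat\bV$ likewise, and put $\widehat\bX=\widehat\bU\bD\widehat\bV^T$.
This is Step~1 of the trial.

A \emph{layering} is a diagonal matrix with diagonal entries in $\cL$. For a
layering $\bTheta'$, put
\[
\|\bF\|_{\bTheta'}=\max\{\|\bF\|_{2,\infty},\|\bF\bTheta'\|_F\}.
\]
Let $\bTheta$ be the layering obtained by rounding each $\min\{D_{ll},1\}$ up
to a level, and define
\begin{align*}
\cC_1&=\{\bF\bTheta\widehat\bV^T:\|\bF\|_{\bTheta}\leq1\},\qquad
\cC_2=\{\widehat\bU\bTheta\bF^T:\|\bF\|_{\bTheta}\leq1\},\\
\cC_3&=\{\bF\bTheta'\bF'^T:\bTheta'\text{ a layering of any size},\
\|\bF\|_{\bTheta'}\leq1,\ \|\bF'\|_{\bTheta'}\leq1\}.
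\end{align*}
These sets are symmetric and convex; for $\cC_3$, concatenate the factors as
in \eqref{eq:concat}. If $\bX=0$, then $\cC_1=\cC_2=\{0\}$.

\begin{lemma}[Localization]\label{lem:local}
Assume A1 and \eqref{eq:normal}, and put $\bE=\bX_*-\widehat\bX$. Then
$\bE\in60(\cC_1+\cC_2+\cC_3)$, and every $\bZ\in\cC_1\cup\cC_2\cup\cC_3$
satisfies $\sn{\bZ}\leq10$.
\end{lemma}

\begin{proof}
Let $\bP=\bU_*\bU_*^T$, $\bQ=\bV_*\bV_*^T$, $\bar\bU=\bP\bU$ and
$\bar\bV=\bQ\bV$. By A1, the rows of $\bar\bU$ and $\bar\bV$ have norm at
most $1$. Also,
\[
\|(\bU-\bar\bU)\bD\|_F=\sqrt\nu\,\|(\bI-\bP)(\bX-\bX_*)\|_F\leq1 .
\]
Let $u,\bar u,\hat u$ be corresponding rows of $\bU,\bar\bU,\widehat\bU$.
Suppose that $l$ is the first coordinate removed from $u$. The first $l$
coordinates of $u$ have norm greater than $2$, so those of $u-\bar u$ have
norm greater than $1$. Hence $|(u-\bar u)\bD|\geq D_{ll}$. The coordinates of
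$\bar u\bD$ from $l$ onward have norm at most $D_{ll}$. It follows that
\[
|(\hat u-\bar u)\bD|^2\leq2\,|(u-\bar u)\bD|^2 ,
\]
and this also holds if nothing is removed. The same argument applies to
$\bV$. Thus $\bA=\bar\bU-\widehat\bU$ and $\bB=\bar\bV-\widehat\bV$ have rows
of norm at most $3$, and $\|\bA\bD\|_F,\|\bB\bD\|_F\leq\sqrt2$.

The rounding satisfies $\Theta_{ll}\leq2D_{ll}+1/n$ and
$D_{ll}/\Theta_{ll}\leq\max\{1,D_{ll}\}$. Therefore
\begin{equation}\label{eq:round}
\|\bF\|_{2,\infty}\leq g,\ \ \|\bF\bD\|_F\leq g
\quad\Longrightarrow\quad
\|\bF\|_{\bTheta}\leq3g,\ \ \|\bF\bD\bTheta^{-1}\|_{\bTheta}\leq2g .
\end{equation}
Put $\bN_0=\bP(\bX_*-\bX)\bQ$. Since $\bX_*=\bar\bU\bD\bar\bV^T+\bN_0$,
\[
\bE=\bA\bD\widehat\bV^T+\widehat\bU\bD\bB^T+\bA\bD\bB^T+\bN_0 .
\]
By \eqref{eq:round} with $g=3$, the first three terms lie in $6\cC_1$,
$6\cC_2$ and $54\cC_3$. Write $\bN_0=\bU_0\bD_0\bV_0^T$, with the
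normalization used for $\bX$. The singular vectors of $\bN_0$ lie in the
ranges of $\bP$ and $\bQ$, so the rows of $\bU_0$ and $\bV_0$ have norm at
most $1$. Moreover,
$\|\bU_0\bD_0\|_F=\|\bV_0\bD_0\|_F=\sqrt\nu\|\bN_0\|_F\leq1$. Applying
\eqref{eq:round} to $\bD_0$ and its rounding gives $\bN_0\in6\cC_3$. This
proves the first claim.

The factorizations $(\bF\bTheta')\bF'^T$ and $\bF(\bF'\bTheta')^T$ show that
\[
\gamma(\bF\bTheta'\bF'^T)\leq\|\bF\|_{\bTheta'}\|\bF'\|_{\bTheta'},
\]
which settles $\cC_3$. For $\cC_1$, write
$\bF\bTheta\widehat\bV^T=\bF\bTheta\bar\bV^T-\bF\bTheta\bB^T$. The first term
lies in $T_*$ and has Frobenius norm at most $\nu^{-1/2}$. The second has
$\gamma$-norm at most $9$. The set $\cC_2$ is treated in the same way.
\end{proof}

Step~2 limits the size of the corruptions. Let $J_e=I_e-\widehat X_e$, and let
$y_e$ be the point of $J_e$ nearest to $0$. Scan $\Gamma$ in order of
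nonincreasing $|y_e|$. Put $e$ into the discarded set $\cD$ if each of its
endpoints has fewer than $2s+1$ edges in $\cD$ so far. Let
$\Gamma'=\Gamma\setminus\cD$.

Let $\cC_4$ be the set of matrices $\bS$ with at most $s$ nonzero entries in
each row and with $\sum_i\max_jS_{ij}^2\leq1$. Let $\cC_5$ consist of their
transposes. Then
\begin{equation}\label{eq:sparse}
\cn{\bS}\leq1,\qquad\|\bS\|_F^2\leq s\qquad(\bS\in\cC_4\cup\cC_5).
\end{equation}

\begin{lemma}[Feasibility]\label{lem:feasible}
Assume A1, A3 and \eqref{eq:normal}. For an absolute constant $C_2$, there is
a matrix $\bY_*\in C_2(\cC_1+\dots+\cC_5)$ with $(\bY_*)_e\in J_e$ for every
$e\in\Gamma'$.
\end{lemma}

\begin{proof}
Call a vertex full if it has $2s+1$ edges in $\cD$. For a full vertex $v$,
let $a_v$ be the least $y_e^2$ among those edges. For other vertices, let
$a_v=0$. Each $e=(i,j)\in\Gamma'$ had a full endpoint when it was scanned, so
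$y_e^2\leq a_i+a_j$. A full vertex has at least $s+1$ edges in
$\cD\setminus\cB$. On these edges $E_e\in J_e$, and hence $|y_e|\leq|E_e|$.
By \eqref{eq:cover},
\[
(s+1)\sum_va_v\leq2\|P_{\cD}\bE\|_F^2\leq2(2s+1)\cn{\bE}^2 .
\]
Let $\bS_*$ equal $y_e-E_e$ on $\cB\cap\Gamma'$ and $0$ elsewhere. Then
$\cn{\bS_*}\leq3\cn{\bE}\leq C$, by Lemma~\ref{lem:local} and
\eqref{eq:compare}. Take an optimal cover of $\bS_*$, and assign each entry
to an endpoint of larger weight. Since $\deg\cB\leq s$, this shows that
$\bS_*\in\sqrt2\cn{\bS_*}(\cC_4+\cC_5)$. The matrix $\bY_*=\bE+\bS_*$ has the
required properties.
\end{proof}

\subsection{Computing the correction}\label{sec:inner}

Step~3 alternates between two routines. One chooses a signed weighting $\bG$
of the violated observations. The other finds matrices that are well
correlated with $\bG$. The following two lemmas are proved in
Appendices~\ref{app:oracle} and~\ref{app:approach}.

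\begin{lemma}[Linear optimization]\label{lem:oracle}
Given $\bG$ supported on $\Gamma$, a randomized routine uses
$\tO(|\Gamma|+nr)$ operations and determines matrices
$\bar\bZ^{(h)}\in\cC_h$ with
\[
\langle\bG,\bar\bZ^{(h)}\rangle\geq2^{-18}\sup_{\bZ\in\cC_h}\langle\bG,\bZ\rangle,
\qquad h=1,\dots,5 .
\]
For $h=4,5$ the matrix is explicit and supported on $\Gamma$. For $h\leq3$ it
has, up to transposition, the form $\bA\bB^T$ with $\|\bA\|_F\leq1$ and
$\|\bB\|_{2,\infty}\leq2$. These factors have at most $n|\cL|$ columns, and
each can be applied to a vector in $\tO(|\Gamma|+nr)$ operations. Randomness
is used only to estimate norms. The conclusions hold whenever all estimates
are accurate, which has probability at least $1-1/(10M)$.
\end{lemma}

\begin{lemma}[Approaching the intervals]\label{lem:approach}
There is a deterministic rule that, from the intervals $J_e$ and matrices
$\bZ_1,\dots,\bZ_\ell$, computes a matrix $\bG_\ell$ supported on $\Gamma'$,
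with the following property. Let $(\bY_*)_e\in J_e$ for $e\in\Gamma'$, and let
$\beta\geq\max\{1,\cn{\bY_*}\}$. Suppose that random matrices
$\bZ_1,\dots,\bZ_M$ satisfy, for $0\leq\ell<M$,
\[
\Ex\bigl[\langle\bG_\ell,\bZ_{\ell+1}\rangle\mid\bZ_1,\dots,\bZ_\ell\bigr]
\geq\langle\bG_\ell,\bY_*\rangle,\qquad\Ex\cn{\bZ_{\ell+1}}^2\leq\beta^2 .
\]
Then there is a random matrix $\bR$ such that
\[
\Bigl(\frac1M\sum_{\ell=1}^M\bZ_\ell+\bR\Bigr)_e\in J_e\quad(e\in\Gamma'),
\qquad\Ex\cn{\bR}^2\leq\frac{C\beta^2\log^3n}{M}.
\]
If $M$ and the entries of $\bY_*$ and of all $\bZ_\ell$ are at most $n^{C}$ in
absolute value, each round costs $\tO(|\Gamma|+n)$ operations.
\end{lemma}

In round $\ell=1,\dots,M$, apply Lemma~\ref{lem:oracle} to $\bG_{\ell-1}$.
For $h\leq3$, replace the product $\bA\bB^T$ by the rank-one matrix
$(\bA\bomega)(\bB\bomega)^T$, where $\bomega$ is a fresh vector of independent
random signs. Call the result, transposed if necessary, $\bZ^{(h)}$. Its
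conditional mean is $\bar\bZ^{(h)}$. Set
\begin{equation}\label{eq:rounds}
\bZ_\ell'=2^{18}C_2\sum_{h\leq3}\bZ^{(h)},\qquad
\bS_\ell=2^{18}C_2\bigl(\bar\bZ^{(4)}+\bar\bZ^{(5)}\bigr),\qquad
\bZ_\ell=\bZ_\ell'+\bS_\ell .
\end{equation}
The correction is $\bDelta=M^{-1}\sum_\ell\bZ_\ell'$. The sparse terms
$\bS_\ell$ absorb the corruptions and are not added to the estimate.

\subsection{Uniform improvement and the convergence theorem}

\begin{lemma}[Uniform improvement]\label{lem:improve}
Assume A1--A3 and the event $\mathcal E$, and let $C_0,C_1,C_3$ be
sufficiently large absolute constants. Suppose that $\rank(\bX)\leq r$,
$\|\bX-\bX_*\|_F\leq\rho$ and $\rho\geq C_3\zeta$. With probability at least
$4/5$, a trial from $(\bX,\rho)$ finishes in $\tO((|\Gamma|+\nu n^2)\nu n)$
operations and returns $\bX^+$ with $\|\bX^+-\bX_*\|_F\leq\rho/6$.
\end{lemma}

\begin{proof}
We analyze the trial with no limit on the operation count, and with any
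inaccurate norm estimates replaced by exact values. This replacement occurs
with probability at most $1/10$. We work in the scaling \eqref{eq:normal}.

\emph{The inner loop.} The first hypothesis of Lemma~\ref{lem:approach}
follows from Lemmas~\ref{lem:feasible} and~\ref{lem:oracle} and
\eqref{eq:rounds}. For the second, use \eqref{eq:cover}, Cauchy--Schwarz and
the standard moment bounds for sums of random signs:
\begin{equation}\label{eq:sketch}
\Ex\cn{(\bA\bomega)(\bB\bomega)^T}^2
\leq\bigl(\Ex|\bA\bomega|^4\bigr)^{1/2}
\bigl(\Ex\|\bB\bomega\|_\infty^4\bigr)^{1/2}\leq C\log n .
\end{equation}
Together with \eqref{eq:sparse} and $\cn{\bY_*}\leq C$, this allows
$\beta^2=C\log n$. Put $\bS=M^{-1}\sum_\ell\bS_\ell$. Then
\begin{equation}\label{eq:fit}
(\bDelta+\bS+\bR)_e\in J_e\quad(e\in\Gamma'),\qquad
\|\bS\|_F^2\leq Cs,\qquad\Ex\cn{\bR}^2\leq\frac{C\log^4n}{M}.
\end{equation}

\emph{Removing the sketch.} Define $\bar\bDelta$ in the same way as $\bDelta$,
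with $\bar\bZ^{(h)}$ in place of $\bZ^{(h)}$. Then $\bDelta-\bar\bDelta$ is an
average of martingale differences. By \eqref{eq:cover} and
\eqref{eq:sketch}, every fixed set $\cS$ of entries satisfies
\begin{equation}\label{eq:mart}
\Ex\|P_{\cS}(\bDelta-\bar\bDelta)\|_F^2\leq\frac{C\deg(\cS)\log n}{M}.
\end{equation}
Put $\bW=\bar\bDelta-\bE$. Lemma~\ref{lem:local} and the triangle inequality
give $\sn{\bW}\leq C$, with no logarithmic factor.

\emph{The error on the hidden sample.} Let
$e\in\Omega_+\setminus(\cB\cup\cD)$. Since $\zeta<\infty$, this entry belongs
to $\Gamma'$. Because $\sup J_e-E_e=\sup I_e-(\bX_*)_e\geq0$,
\eqref{eq:fit} gives
\[
(W_e)_+\leq\bigl(\sup I_e-(\bX_*)_e\bigr)+|S_e|+|R_e|+|\Delta_e-\bar\Delta_e| .
\]
The set $\cB\cup\cD$ has degree at most $3s+1$, so
$\|P_{\cB\cup\cD}\bW\|_F^2\leq C(s+1)$ by \eqref{eq:cover} and
\eqref{eq:compare}. Using $\deg\Omega_+\leq2np$ together with
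\eqref{eq:cover}, \eqref{eq:zeta}, \eqref{eq:fit} and \eqref{eq:mart}, we
obtain
\[
\Ex\|P_{\Omega_+}\bW_+\|_F^2
\leq C\Bigl(p\zeta^2+s+1+\frac{np\log^4n}{M}\Bigr).
\]
The same bound holds for $-\bW$ on $\Omega_-$.

\emph{Conclusion.} Apply \eqref{eq:rip} to $\bW$ on $\Omega_+$ and to $-\bW$
on $\Omega_-$. Then use \eqref{eq:mart} with $\cS$ the set of all entries.
This gives
\[
\Ex\|\widehat\bX+\bDelta-\bX_*\|_F^2
\leq C\Bigl(\zeta^2+\frac{s+\log n}{p}+\frac{n\log^4n}{M}\Bigr).
\]
Since $\rank(\bX_*)\leq r$, the map $\mathcal P_r$ at most doubles the
distance to $\bX_*$. Undoing the scaling, we get
\[
\Ex\|\bX^+-\bX_*\|_F^2
\leq C\zeta^2+C\rho^2\Bigl(\frac{\nu(s+\log n)}{p}+\frac{\nu n\log^4n}{M}\Bigr)
\leq C\rho^2\Bigl(\frac1{C_3^2}+\frac1{C_0}+\frac1{C_1}\Bigr).
\]
The constant $C$ does not depend on $C_0,C_1,C_3$, so the right side can be
made at most $\rho^2/360$. By Markov's inequality, the error exceeds $\rho/6$
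with probability at most $1/10$.

\emph{Cost.} Steps 1 and 2 cost $\tO(|\Gamma|r+nr^2)$. The entries of $\bY_*$
and $\bZ_\ell$ are at most $Cn|\cL|$ in absolute value, so each of the $M$
rounds costs $\tO(|\Gamma|+nr)$. The matrix $\widehat\bX+\bDelta$ has factors
with at most $r+3M$ columns, so Step~4 costs $O(n(r+3M)^2)$. Since
$r\leq\nu n$, the total is as stated.
\end{proof}

\begin{theorem}[Global linear convergence from adversarial data]\label{thm:main}
Assume A1--A2. On the event $\mathcal E$, which has probability at least
$1-n^{-10}$, the following holds for all data satisfying A3. Let $\bX^{(0)}$
be any matrix of rank at most $r$, and let $\|\bX^{(0)}-\bX_*\|_F\leq\rho_0$.
For every $k$, with probability at least $1-k\delta$ over its internal
randomness, the algorithm of Section~\ref{sec:alg} satisfies
\begin{equation}\label{eq:main}
\|\bX^{(k)}-\bX_*\|_F\leq\max\{2^{-k}\rho_0,\;C\zeta\}.
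\end{equation}
Every iterate has rank at most $r$, and every iteration uses
$\tO\bigl((|\Gamma|+\mu r_*n)\,\mu r_*\bigr)$ operations.
\end{theorem}

\begin{proof}
Suppose that $\|\bX^{(k)}-\bX_*\|_F\leq\rho_k$ and $\rho_k\geq C_3\zeta$. By
Lemma~\ref{lem:improve} and the Chernoff bound, with probability at least
$1-\delta$ more than half of the trials end within $\rho_k/6$ of $\bX_*$.
Each of these outputs passes the selection test. Conversely, any output that
passes is within $\rho_k/3$ of one of them. Hence
$\|\bX^{(k+1)}-\bX_*\|_F\leq\rho_k/2=\rho_{k+1}$.

By induction, the error is at most $\rho_k$ up to and including the first
index $k_0$ with $\rho_{k_0}<C_3\zeta$, if there is one. Iteration $k$ never
moves the estimate by more than $2\rho_k$. All later errors are therefore at
most $\rho_{k_0}+2\sum_{k\geq k_0}\rho_k=5\rho_{k_0}\leq5C_3\zeta$. The
operation count follows from the limit imposed on each trial.
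\end{proof}

\paragraph{Role of the initial radius.}
The bound $\rho_0$ affects the number of iterations only through its
logarithm, and it does not enter the sample size. For exact data with $s=0$
and $\Omega_+=\Omega_-\subseteq\Gamma$, it can be computed. Applying
\eqref{eq:rip} to $\pm\bX_*\in T_*$ and using \eqref{eq:A2} gives
$\|\bX_*\|_F\leq Cn\|P_\Gamma\bX_*\|_\infty$, which serves as $\rho_0$ for
$\bX^{(0)}=0$.

\section{Consequences and sharpness}\label{sec:cons}

\subsection{Semi-random and one-bit completion}

In both corollaries the operation count is that of Theorem~\ref{thm:main},
and the bound holds with probability at least $1-n^{-10}-k\delta$.

\begin{corollary}[Semi-random completion]\label{cor:semi}
Assume A1, and let $\Omega$ contain each entry independently with probability
$p\geq C_0\mu r_*(s+\log n)/n$. After seeing $\Omega$, an adversary chooses
$\Gamma\supseteq\Omega$ and reports a value $o_e$ for each $e\in\Gamma$.
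Suppose that, for a known $\xi\geq0$, we have $|o_e-(\bX_*)_e|\leq\xi$ except
at $s$ or fewer entries in each row and column. Then
\[
\|\bX^{(k)}-\bX_*\|_F\leq\max\{2^{-k}\rho_0,\;Cn\xi\}.
\]
\end{corollary}

\begin{proof}
Take $I_e=[o_e-\xi,o_e+\xi]$ and $\Omega_+=\Omega_-=\Omega$. On $\mathcal E$,
we have $\zeta^2\leq4\xi^2|\Omega|/p\leq8n^2\xi^2$.
\end{proof}

By coupling, the corollary includes independent sampling with arbitrary
unknown probabilities $p_e\geq p$. No upper bound on $p_e/p$ is needed.

\begin{corollary}[One-bit completion]\label{cor:onebit}
Assume A1 and $\|\bX_*\|_\infty\leq R/2$. Sample each entry independently with
probability $m/n^2$, where $m\geq4C_0\mu r_*n(s+\log n)$. For each sampled
entry, draw an independent threshold $\theta_e$ uniformly from $[-R,R]$, and
reveal $\theta_e$ and the sign of $(\bX_*)_e-\theta_e$. An adversary may then
flip $s$ signs in each row and column. Then
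\[
\frac{\|\bX^{(k)}-\bX_*\|_F}{n}
\leq\max\Bigl\{\frac{2^{-k}\rho_0}{n},\;
CR\,\frac{\mu r_*n(s+\log n)}{m}\Bigr\}.
\]
\end{corollary}

\begin{proof}
Let $I_e$ be the closed half-line indicated by the reported sign. Put
$\xi=2C_0R\mu r_*n(s+\log n)/m$, so that $\xi\leq R/2$. Let $\Omega_\pm$ be
the set of sampled entries with $0<\pm(\theta_e-(\bX_*)_e)\leq\xi$. These sets
satisfy A2 with $p=m\xi/(2Rn^2)=C_0\nu(s+\log n)$. Every summand in
\eqref{eq:zeta} is at most $\xi^2$. Hence $\zeta\leq2n\xi$ on $\mathcal E$.
\end{proof}

\subsection{Sharpness of the sampling condition and the one-bit rate}

The term $\nu\log n$ in \eqref{eq:A2} is necessary even for exact data with
$\Gamma=\Omega$, as long as $\nu\log n$ is below a constant~\cite{candestao}.
The next result treats the term $\nu s$ and the rate in
Corollary~\ref{cor:onebit}.

\begin{proposition}[Lower bounds]\label{prop:sharp}
\leavevmode
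\begin{enumerate}
\item Let $1/\nu$ be an integer, let $r_*\leq\nu n$, and suppose that
$p\leq\nu s/2$. There are two distinct matrices satisfying A1 such that, with
probability at least $1/2$, the same data satisfy A3 with $\zeta=0$ for both.
\item Let $n$ be sufficiently large, let $r_*\leq cn$ divide $n$, and let
$r_*n\leq m\leq n^2$. Consider the observations of Corollary~\ref{cor:onebit}
with $s=0$. For every estimator $\widetilde\bX$, there is a target satisfying
A1 with $\mu=4$ and $\|\bX_*\|_\infty\leq R/2$ for which
\[
\Ex\|\widetilde\bX-\bX_*\|_F^2/n^2\geq c\,(Rr_*n/m)^2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For part 1, let $\bX_*$ have $r_*$ diagonal blocks of ones, each of size
$1/\nu$, and zeros elsewhere. Obtain $\bX_*'$ by negating the first row. Take
$\Gamma=\Omega_+=\Omega_-$ and report $\bX_*$ exactly. The two matrices differ
in $1/\nu$ entries. By Markov's inequality, with probability at least $1/2$ at
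most $s$ of these are sampled. They can then serve as the set $\cB$ for
$\bX_*'$.

For part 2, split the columns into $r_*$ equal groups. Let
$(\bX_*)_{ij}=A_{il}$ for $j$ in group $l$, where the entries of
$\bA\in\reals^{n\times r_*}$ are independent and uniform on $[-R/2,R/2]$. The
number $d$ of comparisons involving $A_{il}$ has mean $m/(r_*n)\geq1$. Their
thresholds cut its range into at most $d+1$ intervals. Given the thresholds,
its expected posterior variance is thus at least $R^2/(12(d+1)^2)$. By
Jensen's inequality, the Bayes risk per entry is at least $(Rr_*n/m)^2/48$.

With probability at least $1-2e^{-cn}$, the least singular value of $\bA$ is
at least $R\sqrt n/4$; see \cite[Theorem~4.6.1]{vershynin}. On this event, A1
holds with $\mu=4$. We may clip the entries of $\widetilde\bX$ to
$[-R/2,R/2]$. The complementary event then contributes at most $2R^2e^{-cn}$
to the risk, which is less than half of the lower bound for large $n$.
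\end{proof}

\section{Discussion}\label{sec:disc}

\paragraph{Why additional observations do no harm.}
The usual analysis of ProjGD needs both a lower and an upper curvature bound
for $f$, and extra entries can destroy the upper bound. Our argument uses a
lower bound on the hidden sample. The role of the upper bound is played by
the cover norm, which is controlled on all $n^2$ entries at once. The price
is $\tO(\mu r_*)$ inner rounds. Each round adds only three rank-one terms, so
for bounded coherence the whole loop costs, up to logarithms, as much as one
gradient evaluation at rank $r_*$.

\paragraph{Independence of the inner solver.}
Theorem~\ref{thm:rip} and Lemma~\ref{lem:local} do not refer to the way in
which the correction is found. Any method that finds a nearly consistent point
in a fixed multiple of $\cC_1+\dots+\cC_5$ gives the same contraction. This
is also why constant-factor linear optimization is enough.

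\paragraph{Scope and limitations.}
Theorem~\ref{thm:main} concerns the modified iteration of
Section~\ref{sec:alg}, and makes no claim about plain ProjGD on
\eqref{eq:problem}. The constants and powers of $\log n$ are large, and we do
not claim practical speed. The parameters $\nu$ and $s$ must be supplied.
Noise enters through intervals, so the theorem does not exploit the averaging
of independent Gaussian errors. We do not know whether the factor $\mu$ can
be removed from the running time, or the logarithm from the one-bit rate.

\section{Conclusions}\label{sec:concl}

Entrywise sampling violates restricted strong convexity, but it satisfies the
one-sided inequality \eqref{eq:rip} at the optimal sampling rate. Combined
with convex localization, this inequality yields a low-rank iteration that
converges globally and linearly, independently of the condition number of
$\bX_*$. The guarantee holds in the presence of arbitrary extra observations,
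interval-valued data and an order-optimal number of corruptions. For
polylogarithmic coherence, the cost of each iteration is within logarithmic
factors of the cost of checking a factorization against the data.

\appendix

\section{Proof of Lemma~\ref{lem:oracle}}\label{app:oracle}

In both appendices, $q$ is the least odd integer with $2^q\geq8n|\cL|$. Thus
$5\leq q\leq C\log n$. We use the Johnson--Lindenstrauss lemma in the
following form \cite[Section~5.3]{vershynin}. Multiplying a matrix with at
most $n^C$ rows by $O(\log n)$ Gaussian vectors estimates all its squared row
norms within a factor $1\pm0.1$. The failure probability can be made smaller
than any prescribed power of $1/n$. If $\bG=0$, the routine returns zero
matrices, so assume $\bG\neq0$.

\subsection{The sparse sets}
For each row $i$, select $s$ entries of $\bG$ of largest absolute value, and
let $g_i$ be the sum of these absolute values. Put
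$S_{ij}=\sign(G_{ij})g_i/|g|$ on the selected entries and $S_{ij}=0$
elsewhere. Then $\bS\in\cC_4$ and $\langle\bG,\bS\rangle=|g|$, which is
optimal by Cauchy--Schwarz. If $s=0$, take $\bS=0$. The set $\cC_5$ is handled
by transposition.

\subsection{The sets $\cC_1$ and $\cC_2$}
It suffices to treat $\cC_1$. Let $\widehat\bV_t$ consist of the columns $l$
of $\widehat\bV$ with $\Theta_{ll}=t$, and let $g_{it}$ be the norm of row $i$
of $\bG\widehat\bV_t$. Compute estimates with
$g_{it}\leq\tilde g_{it}\leq2g_{it}$. The supremum over $\cC_1$ is at most
\begin{equation}\label{eq:small}
V_*=\max\Bigl\{\sum_{i,t}t\tilde g_{it}a_{it}:\
\max_i\sum_ta_{it}^2\leq1,\ \sum_{i,t}t^2a_{it}^2\leq1\Bigr\}.
\end{equation}
We may assume $V_*>0$. This value lies between $\max_{i,t}t\tilde g_{it}$ and
$n|\cL|$ times that number. We can therefore list $O(\log n)$ values of
$\theta$, one of which lies in $[V_*/2,V_*]$. For each of them, set
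\[
a_{it}=\frac{t\tilde g_{it}}{w_i+\theta t^2},
\]
where $w_i$ is the first of the numbers $\theta/n,2\theta/n,4\theta/n,\dots$
for which $\sum_ta_{it}^2\leq1$. Finding $w_i$ takes $O(\log n)$ doublings.

Consider a value $\theta\in[V_*/2,V_*]$, and let
\[
V=\sum_{i,t}t\tilde g_{it}a_{it}=\sum_{i,t}(w_i+\theta t^2)a_{it}^2 .
\]
If $w_i>\theta/n$, then $\sum_ta_{it}^2>1/4$, because halving $w_i$ at most
doubles each $a_{it}$. Hence $\sum_iw_i\leq\theta+4V$. Cauchy--Schwarz with
weights $w_i+\theta t^2$ gives
\[
V_*^2\leq V\Bigl(\sum_iw_i+\theta\Bigr)\leq V(2\theta+4V),
\]
so $V\geq V_*/4$. Divide $a$ by $\max\{1,(\sum t^2a_{it}^2)^{1/2}\}$. The
result is feasible in \eqref{eq:small}. Since $\sum t^2a_{it}^2\leq V/\theta$,
its value is at least $\min\{V,\sqrt{V\theta}\}\geq V_*/4$.

Let $a$ be the best feasible point found over all $\theta$. Let $\bF$ have
the column blocks $\bF_t=\diag(a_{it}/\tilde g_{it})\,\bG\widehat\bV_t$, with
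$0/0=0$. Then $\|\bF\|_{\bTheta}\leq1$, and
\[
\langle\bG,\bF\bTheta\widehat\bV^T\rangle
=\sum_{i,t}t\,a_{it}\,g_{it}^2/\tilde g_{it}\geq V_*/16 .
\]
The factors $\bA=\bF\bTheta$ and $\bB=\widehat\bV$ have the stated bounds.
Each can be applied to a vector in $\tO(|\Gamma|+nr)$ operations, without
forming $\bF$.

\subsection{The set $\cC_3$}
We maintain positive vertex weights with $\sum_vw_v=1$, starting from the
uniform weights. For $t\in\cL$, define
\[
\bD_t=\diag(w_i+t^2),\qquad\bD_t'=\diag(w_j+t^2),\qquad
\bK_t=t\,\bD_t^{-1/2}\bG\,\bD_t'^{-1/2}.
\]
Let $\bK$ be block diagonal with blocks $\bK_t$. An element of $\cC_3$ has the
form $\sum_tt\bF_t\bF_t'^T$, where $\sum_t\|\bD_t^{1/2}\bF_t\|_F^2\leq2$ and
$\sum_t\|\bD_t'^{1/2}\bF_t'\|_F^2\leq2$. Thus, for any such weights,
\begin{equation}\label{eq:dual}
\sup_{\bZ\in\cC_3}\langle\bG,\bZ\rangle\leq2\|\bK\| .
\end{equation}

Put
\[
\bH=\bK(\bK^T\bK)^{(q-1)/2},\qquad
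\Psi=\|\bH\|_F^2=\tr(\bK\bK^T)^q,\qquad\sigma=\Psi^{1/(2q)}.
\]
Then $\|\bK\|\leq\sigma\leq2\|\bK\|$. Let $\Psi\pi_{vt}$ be the squared norm
of the row or column $v$ of the block $\bH_t$. The numbers $\pi_{vt}$ sum to
$1$ over the rows and to $1$ over the columns. In $\tO(|\Gamma|+n)$
operations, compute estimates with $\pi_{vt}\leq\tilde\pi_{vt}\leq2\pi_{vt}$
and $\Psi\leq\tilde\Psi\leq2\Psi$. Let $L=2^{13}$, and call $(v,t)$
\emph{heavy} if
\[
\sum_{t'\geq t}\frac{\tilde\pi_{vt'}}{w_v+t'^2}>L .
\]
If the sum of $\tilde\pi_{vt}$ over the heavy pairs is at most $1/64$, stop.
Otherwise, let $t_v$ be the largest heavy level of $v$, and put
$\eta_v=(w_v+t_v^2)/q$. Put $\eta_v=0$ if $v$ has no heavy level. Replace $w$
by $(w+\eta)/(1+\sum_v\eta_v)$, and repeat.

\emph{Termination.} The definition of a heavy pair gives
$L(w_v+t_v^2)\leq\sum_t\tilde\pi_{vt}$. Hence $\sum_v\eta_v\leq4/(qL)$.
Passing from $w$ to $w+\eta$ replaces $\bK$ by $\bS\bK\bS'$, where $\bS$ and
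$\bS'$ are positive diagonal contractions. Their squared entries at heavy
pairs are at most $(1+1/q)^{-1}$. The heavy pairs have $\pi$-mass greater
than $1/128$, so on one side, say the rows, they have mass greater than
$1/256$. The Lieb--Thirring inequality~\cite{liebthirring} states that
$\tr(\bS\bA\bS)^q\leq\tr(\bS^{2q}\bA^q)$ for positive semidefinite $\bS$ and
$\bA$. Since $(\bK\bK^T)^q=\bH\bH^T$ and $(1+1/q)^{-q}\leq1/2$,
\[
\tr(\bS\bK\bS'^2\bK^T\bS)^q\leq\tr(\bS\bK\bK^T\bS)^q
\leq\tr(\bS^{2q}\bH\bH^T)\leq\Bigl(1-\frac1{512}\Bigr)\Psi .
\]
The normalization then multiplies $\Psi$ by at most
$(1+\sum_v\eta_v)^{2q}\leq e^{8/L}=e^{1/1024}$. Each repetition therefore
multiplies $\Psi$ by at most $e^{-1/1024}$. For all weights,
$\|\bG\|/2\leq\|\bK\|\leq2n\|\bG\|$. The procedure thus stops after
$O(q\log n)$ repetitions.

\emph{Output.} At termination, let $\bP_t$ and $\bP_t'$ be the coordinate
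projections onto the rows and columns that are not heavy at level $t$. Define
\[
\bF_t=\frac{\bD_t^{-1/2}\bP_t\bH_t}{\sqrt\Psi},\qquad
\bF_t'=\frac{\bD_t'^{-1/2}\bP_t'\bK_t^T\bH_t}{\sigma\sqrt\Psi},\qquad
\bZ=\frac1L\sum_tt\,\bF_t\bF_t'^T .
\]
We have $\bK^T\bH\bH^T\bK=(\bK^T\bK)^{q+1}\preceq\sigma^2\bH^T\bH$. Hence row
$v$ of $\bF_t$ or $\bF_t'$ has squared norm at most $\pi_{vt}/(w_v+t^2)$, and
it vanishes if $(v,t)$ is heavy. It follows that the concatenated factors
have squared row norms at most $L$. Also, $\sum_tt^2\|\bF_t\|_F^2\leq1$ and
$\sum_tt^2\|\bF_t'\|_F^2\leq1$. Thus $\bZ\in\cC_3$.

The matrices $\bH/\sqrt\Psi$ and $\bK^T\bH/(\sigma\sqrt\Psi)$ have Frobenius
norm at most $1$. The projections remove from each a part of norm at most
$1/8$. Therefore
\[
L\langle\bG,\bZ\rangle\geq\frac{\tr(\bK^T\bK)^{q+1}}{\sigma\Psi}-\frac{\|\bK\|}{4}
\geq(n|\cL|)^{-1/q}\sigma-\frac\sigma4\geq\frac\sigma4 ,
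\]
where the middle step is the power-mean inequality. The routine uses
$\tilde\Psi$ and $\tilde\Psi^{1/(2q)}$ in place of $\Psi$ and $\sigma$. This
shrinks both factors and multiplies $\bZ$ by a number in $[1/4,1]$. By
\eqref{eq:dual}, the output attains at least a fraction $1/(32L)=2^{-18}$ of
the supremum. Its factors are applied to a vector by $O(q|\cL|)$
multiplications with $\bG$ or $\bG^T$.

Finally, $M\leq n^C$. A union bound over the $O(q\log n)$ sketches therefore
gives the stated probability. \qed

\section{Proof of Lemma~\ref{lem:approach}}\label{app:approach}

All matrices in this proof are restricted to $\Gamma'$. Let $\bA_\ell$ be the
average of $\bZ_1,\dots,\bZ_\ell$, with $\bA_0=0$. Let $\bY_\ell$ be its
entrywise projection onto the intervals $J_e$, and put
$\bR_\ell=\ell(\bY_\ell-\bA_\ell)$. For positive vertex weights $a$ and an
edge $e=(i,j)$, write $b_e=a_i+a_j$. Define
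\[
\phi(x,b)=\frac{x^{2q}}{b^{q-1}},\qquad
\Phi(\bR,a)=\sum_va_v+\sum_{e\in\Gamma'}\phi(R_e,b_e),\qquad
\Lambda_v=\sum_{e\ni v}\Bigl(\frac{R_e^2}{b_e}\Bigr)^q .
\]
We call $\Lambda_v$ the load of $v$. The rule starts from $a_v=1/(2n)$ and
keeps all loads of $\bR_\ell$ at most $1$. It outputs
\[
(\bG_\ell)_e=\partial_x\phi\bigl((\bR_\ell)_e,b_e\bigr).
\]

\emph{Updating the weights.} On receiving $\bZ_{\ell+1}$, put
$\bH=\bY_\ell-\bZ_{\ell+1}$. Build a greedy matching by scanning the edges in
order of nonincreasing $H_e^2$. Let $c_v=H_e^2$ if $v$ is matched by the edge
$e$, and let $c_v=0$ if $v$ is unmatched. Then
\begin{equation}\label{eq:greedy}
H_{ij}^2\leq c_i+c_j,\qquad\sum_vc_v\leq2\cn{\bH}^2 ,
\end{equation}
where the second bound follows from \eqref{eq:cover}. Replace $a$ by $a+qc$.
Then visit each vertex once, and multiply $a_v$ by $1+1/q$ for as long as its
load for $\bR_{\ell+1}$ exceeds $1$.

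Raising a weight increases no load, so all loads are at most $1$ after this
pass. While $a_v$ is being raised, its load stays above
$(1+1/q)^{-q}\geq1/3$. Thus
$\partial\Phi/\partial a_v=1-(q-1)\Lambda_v<0$, and the pass does not increase
$\Phi$. A vertex with $a_v\geq2\|\bR_{\ell+1}\|_\infty^2$ has load at most
$n2^{-q}<1$. Under the polynomial bounds in the lemma, each weight is
therefore raised $O(q\log n)$ times. This gives the operation count.

\emph{A scalar inequality.} We claim that, if $z=x^2/b\leq1$, then for every
$y\in\reals$,
\begin{equation}\label{eq:scalar}
\phi(x+y,b+qy^2)\leq\phi(x,b)+\partial_x\phi(x,b)\,y
+Cq^3\Bigl(z^q+\frac1n\Bigr)y^2 .
\end{equation}
Let $g(y)$ denote the left side, and put $u=(x+y)/\sqrt{b+qy^2}$. Then
$g'(0)=\partial_x\phi(x,b)$. Using $\partial_b\phi\leq0$ and
$qy^2\leq b+qy^2$, we find
\[
g''=\partial_{xx}\phi+4qy\,\partial_{xb}\phi+4q^2y^2\,\partial_{bb}\phi
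+2q\,\partial_b\phi
\leq4q^2u^{2q-2}\bigl(1+\sqrt q\,|u|\bigr)^2 .
\]
By Cauchy--Schwarz, $u^2\leq z+1/q\leq2$. If $z\geq1/4$, then
$u^{2q-2}\leq e^4z^{q-1}\leq4e^4z^q$. If $z<1/4$, then
$u^{2q-2}\leq2^{1-q}\leq1/n$. Taylor's theorem now gives \eqref{eq:scalar}.

\emph{Growth of the potential.} We have
$\bR_\ell+\bH=(\ell+1)(\bY_\ell-\bA_{\ell+1})$, and the entries of $\bY_\ell$
lie in the intervals. Hence $|\bR_{\ell+1}|\leq|\bR_\ell+\bH|$ entrywise. The
function $\phi$ is nondecreasing in $|x|$ and nonincreasing in $b$. Let
$\Phi_\ell$ be the potential after round $\ell$. Sum \eqref{eq:scalar} over
the edges, and use \eqref{eq:greedy} and $\Lambda_v\leq1$. This gives
\begin{align*}
\Phi_{\ell+1}
&\leq\Phi_\ell+q\sum_vc_v+\langle\bG_\ell,\bH\rangle
+Cq^3\sum_v(\Lambda_v+1)c_v\\
&\leq\Phi_\ell+\langle\bG_\ell,\bY_\ell-\bZ_{\ell+1}\rangle+Cq^3\cn{\bH}^2 .
\end{align*}
If $(\bG_\ell)_e>0$, then $(\bY_\ell)_e=\min J_e$. If $(\bG_\ell)_e<0$, then
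$(\bY_\ell)_e=\max J_e$. Consequently
$\langle\bG_\ell,\bY_\ell\rangle\leq\langle\bG_\ell,\bY_*\rangle$, and the
inner product above has nonpositive conditional mean. Each entry of
$\bY_\ell$ lies between the corresponding entries of $\bA_\ell$ and $\bY_*$.
Thus
\[
\cn{\bH}\leq\cn{\bA_\ell}+\cn{\bY_*}+\cn{\bZ_{\ell+1}},
\qquad\Ex\cn{\bH}^2\leq9\beta^2 .
\]
Since $\Phi_0=1$, we obtain $\Ex\Phi_M\leq Cq^3\beta^2M$. The load bounds
imply $(\bR_M)_{ij}^2\leq a_i+a_j$, so $\cn{\bR_M}^2\leq\Phi_M$. The matrix
$\bR=\bR_M/M$ has the stated properties. \qed

\end{document}
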